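\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.10in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\cE{\mathcal{E}}
\newcommand\cO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\newcommand{\Lap}[1]{\partial_{#1}\bar\partial_{#1}}

\title[Isotriviality of families of surfaces]{A question of Viehweg--Zuo: Isotriviality of families of surfaces over complements of normal crossings divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

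\subjclass[2020]{14D06, 14D07, 14J10, 32Q45, 32U05}
\keywords{Families of surfaces, isotriviality, discriminants, Higgs bundles, bicanonical forms, plurisubharmonic functions}

\begin{document}

\begin{abstract}
We prove that every smooth family of surfaces of general type over the complement of a normal crossings divisor in $\PP^n$, $n\geq 2$, is birationally isotrivial. For families of surfaces, this answers a question of Viehweg and Zuo. As an application, we obtain a sharp lower bound on the singularities of the discriminant curve of a non-isotrivial family of surfaces over the plane.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

A smooth family of curves of genus at least two over $\PP^1\setminus D$ is isotrivial if $D$ has at most two points, and there are non-isotrivial families as soon as $D$ has three. Projective spaces of dimension $n\geq 2$ behave differently. If $D\subset \PP^n$ is a normal crossings divisor, then $\pi_1(\PP^n\setminus D)$ is abelian \cite{Deligne, Fulton}. By Torelli's theorem, every smooth family of curves over $\PP^n\setminus D$ is therefore isotrivial, however large $D$ may be.

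In this paper we prove the same for families of surfaces, where no Torelli theorem is available; see Theorem \ref{thm:main}.

The problem goes back to Viehweg and Zuo. They showed that a family of canonically polarized manifolds over $\PP^n\setminus D$ is isotrivial if $D$ has fewer than $n$ components, not counting the coordinate hyperplanes. Under the same bound, they obtained restrictions on families over open subsets of abelian varieties and of products of projective spaces \cite[Theorems~0.1 and~0.2]{VZ02}. They then asked whether the bound on the number of components is needed, and observed that on $\PP^n$ it is not if the fibres satisfy the infinitesimal Torelli theorem.

\subsection{Main result}
A \emph{family of surfaces} is a smooth projective morphism $f\colon V\to U$ with connected two-dimensional fibres. It is \emph{birationally isotrivial} if all its fibres are birational to one another. We will assume that the bigenus $P_2=h^0(\omega^{\otimes 2})$ of the fibres is positive. This holds for every surface of general type and, more generally, for every non-ruled surface with $\chi(\cO)>0$. If such fibres are minimal, then they are birational only if they are isomorphic.

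\begin{theorem}[Isotriviality]\label{thm:main}
Let $n\geq 2$ and let $D\subset \PP^n$ be a normal crossings divisor. Then every family of surfaces with $P_2>0$ over $\PP^n\setminus D$ is birationally isotrivial.
\end{theorem}

The essential case is $n=2$, where $D$ is an arbitrary nodal curve. We make no assumption on the way the family degenerates along $D$.

Theorem \ref{thm:main} is a special case of a result on divisors with positive normal bundle. Let $D$ be a normal crossings divisor on a smooth projective variety $Y$, and let $C$ be an irreducible component of $D$. The normalization $\widetilde C$ is smooth and immersed in $Y$. We say that $C$ is \emph{positive} if the normal bundle of $\widetilde C\to Y$ has a smooth Hermitian metric whose curvature has at least one positive eigenvalue at every point. For example, $C$ is positive if $\dim Y\geq 2$ and this normal bundle is ample.

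\begin{theorem}\label{thm:general}
Let $Y$ be a smooth projective variety and let $D\subset Y$ be a normal crossings divisor whose components are all positive. Assume that $T_Y$ is globally generated, or that $\Omega^1_Y$ is not pseudo-effective. Then every family of surfaces with $P_2>0$ over $Y\setminus D$ is birationally isotrivial.
\end{theorem}

The second alternative covers all rationally connected varieties. The first covers the other ambient spaces in the question of Viehweg--Zuo.

\begin{corollary}\label{cor:products}
Let $Y$ be a product of abelian varieties and projective spaces, and let $D=\sum D_i$ be a simple normal crossings divisor on $Y$ with $c_1(D_i)^2\neq 0$ in $\mathrm H^4(Y,\QQ)$ for every $i$. Then every family of surfaces with $P_2>0$ over $Y\setminus D$ is birationally isotrivial.
\end{corollary}

The condition $c_1(D_i)^2\neq 0$ cannot be dropped. Indeed, the product of two non-isotrivial families of curves is a family of surfaces over the complement of a union of fibres in, say, $\PP^1\times\PP^1$.

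The proof has two steps. First, we construct a seminorm $N$ on the tangent bundle of the base which is plurisubharmonic, is bounded by the Poincar\'e metric, and vanishes identically only if the family is birationally isotrivial (Theorem \ref{thm:norm}). To do so, we take the square root of a bicanonical form, measure the image of this root under the Higgs field of the resulting double cover, and maximize over all bicanonical forms. Second, we show by a maximum principle that $N$ stays bounded along every positive component of the boundary (Proposition \ref{prop:boundary}). Thus $N$ extends to $Y$, where it has to vanish.

These steps relate to earlier work as follows.
\begin{enumerate}
\item The use of the Higgs bundles of cyclic covers branched along pluricanonical divisors, as a substitute for a Torelli theorem, is due to Viehweg--Zuo \cite{VZ01, VZ02}. They fix one section and iterate the Higgs field. We apply the Higgs field once and let the section vary.
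\item Schumacher, To--Yeung and Deng \cite{Schumacher, ToYeung, Deng} construct Finsler metrics of negative holomorphic sectional curvature from iterated Kodaira--Spencer maps. Our second step needs two further properties: the triangle inequality, and plurisubharmonicity in all directions.
\item For a family of curves, our construction gives the Teichm\"uller norm. The relation between that norm and the Hodge theory of the square root of a quadratic differential is classical; see for instance \cite{Forni}.
\item For period maps, the negativity of normal bundles at infinity was studied by Green--Griffiths--Robles \cite{GGR}. Our second step is in the same spirit. Its proof uses the analytic discs familiar from Hartogs' theorem in place of monodromy.
\end{enumerate}

\subsection{Motivation: topological hyperbolicity}
The base of a family of canonically polarized manifolds with maximal variation is of log-general type \cite{CP}, and such families are isotrivial over special varieties \cite{Taji}. These theorems give no information on $\PP^n\setminus D$ once $\deg D\geq n+2$. Neither does Kobayashi hyperbolicity in general, since the complement of $2n+1$ hyperplanes in general position is hyperbolically embedded \cite{Green}.

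L\"u, Sun and Zuo \cite{LSZ} proposed that moduli spaces should also be hyperbolic in a topological sense. In particular, the base of a non-isotrivial family should have an infinite non-abelian fundamental group. They verified this in the presence of a non-constant period map, and for elliptic surfaces of Kodaira dimension one without multiple fibres. For surfaces of general type, the period map may have positive-dimensional fibres \cite{Todorov}, and it is constant if $p_g=q=0$. Theorem \ref{thm:main} confirms the prediction of \cite{LSZ} for all surfaces of general type over the standard examples of varieties with abelian fundamental group.

\subsection{Application to discriminant curves}
Our method also allows the discriminant to have worse singularities than nodes.

\begin{theorem}[Discriminants have many cusps]\label{thm:cusps}
Let $D\subset \PP^2$ be a reduced curve whose singularities are nodes and ordinary cusps. Assume that $\PP^2\setminus D$ carries a family of surfaces with $P_2>0$ which is not birationally isotrivial. Then some irreducible component $C$ of $D$ satisfies
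\[
(\deg C)^2\leq 2\cdot\#\{\text{nodes of } C\}+6\cdot\#\{\text{cusps of } C\}.
\]
\end{theorem}

Equality holds for a family of Kummer surfaces over the complement of Zariski's six-cuspidal sextic; see Remark \ref{rem:sharp}. The opposite inequality, imposed on every component, is precisely Nori's condition for $\pi_1(\PP^2\setminus D)$ to be abelian \cite[\S 6]{Nori}. Theorem \ref{thm:plane} treats arbitrary singularities.

\subsection{An open problem}
We do not treat the non-ruled surfaces with $P_2=0$, which are birational to free quotients of products of curves. More importantly, the question of Viehweg--Zuo is not settled here for fibres of dimension at least three. The arguments of Sections \ref{section:proof} and \ref{section:plane} do not involve the fibres, so a positive answer to the following question would settle it.

\begin{question}
Does Theorem \ref{thm:norm} hold for families of canonically polarized manifolds of any dimension?
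\end{question}

Our proof uses that a Higgs field of weight two is determined by its restriction to the $(2,0)$-part.

\begin{con}
We work over $\CC$, and varieties are irreducible. Normal crossings divisors are reduced, and their components may be singular. We say that $\Omega^1_Y$ is pseudo-effective if $\cO(1)$ is pseudo-effective on the bundle of lines in $T_Y$. The constant $-\infty$ counts as plurisubharmonic. For a $(1,0)$-vector $v$, we write $\Lap{v}$ for the Levi form evaluated on $v$.

Let $\Delta_r\subset \CC$ be the disc of radius $r$, and let $\Delta=\Delta_1$. A \emph{chart} of an $n$-dimensional complex manifold $U$ is a local biholomorphism $\Delta^n\to U$, which need not be injective. When working in a chart, we pull back all objects to $\Delta^n$ and trivialize all holomorphic vector bundles there.
\end{con}

\section{The bundle of bicanonical forms}\label{section:bicanonical}

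In this section and the next, $U$ is a smooth quasi-projective variety of dimension $n\geq 1$, and $f\colon V\to U$ is a family of surfaces with $P_2>0$. Since $P_2$ is a deformation invariant \cite{Iitaka}, the sheaf $f_*\omega_{V/U}^{\otimes 2}$ is locally free and commutes with base change. Let $\pi\colon \cE\to U$ be its total space. The points of $\cE$ are the pairs $x=(y,s)$ with $y\in U$ and $s\in \cE_y=\mathrm H^0(V_y,\omega_{V_y}^{\otimes 2})$.

\subsection{The $L^1$-norm}
If $s=\varphi\,(dz_1\wedge dz_2)^{\otimes 2}$ in local coordinates, then $|s|:=|\varphi|\,dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2$ is a well-defined measure on $V_y$. Following Narasimhan--Simha \cite{NS}, we set
\[
\Phi(y,s)=2\int_{V_y}|s|.
\]
This is a continuous function on $\cE$ and a norm on each fibre.

\begin{lemma}\label{lem:quasipsh}
Fix a chart of $U$ and $r<1$. There is a constant $A_0$ such that, along every affine line $t\mapsto (y+t\xi,s+t\sigma)$, the inequality of distributions
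\[
\Lap{t}\Phi\geq -A_0|\xi|^2\,\Phi
\]
holds over $\Delta_r^n$.
\end{lemma}

\begin{proof}
Cover the part of the family over $\overline{\Delta_r^n}$ by finitely many coordinate neighbourhoods in which $f$ is the projection $(y,z)\mapsto y$. Choose smooth real functions $\chi_\alpha$, compactly supported in these neighbourhoods, with $\sum\chi_\alpha^2=1$ over $\Delta_r^n$. Along the line we have
\[
\Phi=8\sum_\alpha\int\chi_\alpha^2\,|\varphi_\alpha|\,d\lambda(z),
\]
where $\varphi_\alpha$ is holomorphic in $(t,z)$ and $\lambda$ is Lebesgue measure. Write $\chi=\chi_\alpha$ and $h=(|\varphi_\alpha|^2+\eta)^{1/2}$ with $\eta>0$. As $\log h$ is subharmonic in $t$, we have $h_{t\bar t}\geq |h_t|^2/h$. Hence
\[
(\chi^2h)_{t\bar t}\geq \chi^2\frac{|h_t|^2}{h}-4|\chi|\,|\chi_t|\,|h_t|-|(\chi^2)_{t\bar t}|\,h\geq -\left(4|\chi_t|^2+|(\chi^2)_{t\bar t}|\right)h.
\]
The factor in parentheses is $O(|\xi|^2)$ and vanishes outside the support of $\chi$. Now integrate in $z$, sum over $\alpha$, and let $\eta\to 0$.
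\end{proof}

\subsection{Positivity}
Let $g\colon X\to B$ be a surjective morphism from a smooth projective threefold to a smooth projective curve. Assume that its general fibre $F$ is connected with $P_2(F)>0$, and that its geometric generic fibre is not birational to a surface defined over $\CC$. We will use the following two results.
\begin{enumerate}
\item[(a)] The bundle $g_*\omega_{X/B}^{\otimes \nu}$ is nef for every $\nu\geq 1$, and it is non-zero and ample for some $\nu$. See \cite[Theorem~1.1]{Kawamata} and \cite[Lemma~2.4]{VZ01}.
\item[(b)] If a line bundle $L$ on $X$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor $\Gamma$ such that $(F,\Gamma|_F)$ is klt, then $g_*(\omega_{X/B}\otimes L)$ is nef. Indeed, it contains a nef subsheaf of full rank by \cite[Lemma~2.3]{VZ01}.
\end{enumerate}
The next lemma is a standard consequence of these, by the methods of Esnault and Viehweg. We include the argument because we need the exponent $\nu=2$.

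\begin{lemma}\label{lem:degree}
The bundle $g_*\omega_{X/B}^{\otimes 2}$ has positive degree.
\end{lemma}

\begin{proof}
This bundle does not depend on the smooth birational model of $X$ over $B$. We may thus assume that $F$ is minimal, so that $\omega_F$ is semi-ample. Write $K=K_{X/B}$, and fix a point $b\in B$. By the ampleness in (a), we have $K\sim_\QQ\Gamma_1+c\,g^*b$ with $\Gamma_1$ effective and $c>0$. Choose a rational $\eps\in(0,1)$ such that $(F,\eps\Gamma_1|_F)$ is klt, and set $\eta=\eps c/2$.

By the nefness in (a), a sufficiently divisible multiple of $K+\eta\, g^*b$ has no base points on $F$. Hence, by Bertini's theorem, there is an effective $\Gamma_2\sim_\QQ K+\eta\, g^*b$ such that $(F,\Gamma|_F)$ is klt, where $\Gamma=\eps\Gamma_1+(1-\eps)\Gamma_2$. Note that
\[
K\sim_\QQ\Gamma+c'g^*b,\qquad c'=\eps c-(1-\eps)\eta>0.
\]
Choose a finite cover $\tau\colon B'\to B$, \'etale over the critical values of $g$, such that $c'\deg\tau$ is an integer. Then $X'=X\times_BB'$ is smooth. As $\mathrm{Pic}^0(B')$ is divisible, there is a line bundle $A\sim_\QQ c'\tau^*b$ on $B'$. Apply (b) to $X'\to B'$ and to the twist of $\omega_{X'/B'}$ by the pull-back of $A^{-1}$. By flat base change, $\tau^*g_*\omega_{X/B}^{\otimes 2}\otimes A^{-1}$ is nef. Since $\deg A>0$, the lemma follows.
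\end{proof}

\begin{proposition}\label{prop:flat}
If $\log\Phi$ is plurisubharmonic outside the zero section of $\cE$, then $f$ is birationally isotrivial.
\end{proposition}

\begin{proof}
Suppose that two fibres are not birational. Pull back $f$ to the normalization of an irreducible curve through the corresponding points. The geometric generic fibre of the new family is not birational to a surface $F$ defined over $\CC$. Otherwise, after a finite base change, there would be a birational map over the base to the constant family with fibre $F$. A birational map between smooth varieties, proper over the base, contracts only ruled divisors, so every fibre would be birational to $F$ (this is the argument of \cite{MatMum}).

After a further finite base change, the family has a semistable model $g\colon X\to B$ over a smooth projective curve. By Lemma \ref{lem:degree}, the dual of $g_*\omega_{X/B}^{\otimes 2}$ is not nef. Thus there are a finite cover $\tau\colon B'\to B$ and a line subbundle $A\subset\tau^*g_*\omega_{X/B}^{\otimes 2}$ of positive degree.

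Let $s$ be a local generator of $A$. By assumption, $\log\Phi(s)$ is subharmonic outside a finite subset of $B'$. Locally on $X$, the map $g$ is given by $z_1\cdots z_j$ with $j\leq 3$, and $\omega_{X/B}$ is generated by $\frac{dz_2}{z_2}\wedge\dots\wedge\frac{dz_j}{z_j}\wedge dz_{j+1}\wedge\dots\wedge dz_3$. It follows that $\Phi(s)=O(|\log|t||^2)$, where $t$ is a coordinate centred at any point of $B'$. Therefore $\log\Phi(s)$ extends to a subharmonic function across the finite subset. So $\Phi$ defines a singular metric of semi-negative curvature on $A$, which contradicts $\deg A>0$.
\end{proof}

\section{A plurisubharmonic norm on the tangent bundle}\label{section:norm}

The aim of this section is the following result.

\begin{theorem}[The bicanonical norm]\label{thm:norm}
There is a function $N\colon T_U\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item It is a seminorm on each tangent space, and $\log N$ is plurisubharmonic on $T_U$.
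\item In every chart, $N(\partial/\partial y_j)\leq \sqrt2/(1-|y_j|^2)$ for $j=1,\dots,n$.
\item In no chart is the function $N(\partial/\partial y_1)$ a positive constant.
\item If $N$ vanishes identically, then $f$ is birationally isotrivial.
\end{enumerate}
\end{theorem}

\subsection{Starting point: the bicanonical double covers}
In the fibre product over $U$ of $\cE$ and the total space of $\omega_{V/U}$, consider the subscheme $Z'$ defined by $w^2=s$. It is an integral double cover of $V\times_U\cE$. The group $\CC^*$ acts on it by $\lambda\cdot(w,s)=(\lambda w,\lambda^2s)$, and $\lambda=-1$ is the covering involution $\iota$. Choose an equivariant projective resolution $Z\to Z'$.

Let $\cE^\circ$ be the set of $x=(y,s)$ such that $s\neq0$, the morphism $Z\to\cE$ is smooth along $Z_x$, and no component of $Z_x$ lies in the exceptional locus of $Z\to Z'$. This is a dense Zariski open subset of $\cE$, stable under scaling. For $x\in\cE^\circ$, the surface $Z_x$ is a resolution of the double cover of $V_y$ defined by $s$. It may be disconnected. The tautological form $w$ pulls back to a holomorphic $2$-form $a$ on $Z_x$ with
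\[
a^{\otimes 2}=s,\qquad \iota^*a=-a.
\]

Choose an $\iota$-invariant relatively ample class on $Z$. The anti-invariant parts of the primitive cohomology groups $\mathrm H^2_{\mathrm{prim}}(Z_x,\CC)$ form a variation of Hodge structure
\[
H=H^{2,0}\oplus H^{1,1}\oplus H^{0,2}
\]
on $\cE^\circ$, polarized by the cup product $Q$. We write $(\ ,\ )$ and $|\cdot|$ for the Hodge metric. Then $a$ is a nowhere vanishing holomorphic section of $H^{2,0}$, and $|a|^2=\Phi$.

We recall the formulas of Griffiths \cite{Griffiths}; see also \cite[\S7]{Schmid}. In the direction of a $(1,0)$-vector $v$, the Gauss--Manin connection decomposes as $\nabla_v=\nabla'_v+\theta_v$. Here $\nabla'$ is the Chern connection of the Hodge bundles, and $\theta_v\colon H^{p,q}\to H^{p-1,q+1}$ is the Higgs field. The latter is holomorphic and satisfies $\theta_v\theta_w=\theta_w\theta_v$. Let $\beta$ be a nowhere vanishing holomorphic section of some $H^{p,q}$ along a parametrized holomorphic curve with tangent vector $v$. Then
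\begin{equation}\label{eq:griffiths}
\Lap{v}\log|\beta|^2=\frac{|(\nabla'_v\beta)^\perp|^2+|\theta_v^*\beta|^2-|\theta_v\beta|^2}{|\beta|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $\beta$. Finally, $\theta_v$ is skew-adjoint for $Q$. As the weight is two, this gives an equality of operator norms
\begin{equation}\label{eq:transpose}
\|\theta_v\colon H^{1,1}\to H^{0,2}\|=\|\theta_v\colon H^{2,0}\to H^{1,1}\|.
\end{equation}

We identify the vertical tangent vectors of $\cE$ at $(y,s)$ with the elements $\sigma\in\cE_y$.

\begin{lemma}\label{lem:vertical}
Let $x=(y,s)\in\cE^\circ$. For every $\sigma\in\cE_y$ we have $\theta_\sigma a=0$. Moreover, $\sigma\mapsto\nabla_\sigma a$ is an isomorphism $\cE_y\to H^{2,0}_x$.
\end{lemma}

\begin{proof}
Over $\cE^\circ_y$, the total space of the family maps to the total space of $\omega_{V_y}$. So $a$ is the restriction to the fibres of an absolute holomorphic $2$-form $\widetilde a$. The class $\nabla_\sigma a$ is represented by the restriction to $Z_x$ of the contraction of $d\widetilde a$ with a smooth $(1,0)$-lift of $\sigma$. Since $d\widetilde a$ is a holomorphic $3$-form, this restriction is independent of the lift and is holomorphic. On a dense open subset of $Z_x$ it equals $\frac{\sigma}{2s}\,a$, as one sees by differentiating $\sqrt s$. This shows that $\theta_\sigma a=0$ and that our map is injective.

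Conversely, let $e$ be an anti-invariant holomorphic $2$-form on $Z_x$. Then $e\otimes a$ is invariant, so it is the pull-back of a rational bicanonical form $\sigma$ on $V_y$, and $e=\frac{\sigma}{s}\,a$. We have to show that $\sigma$ is regular along each prime divisor $\Gamma\subset V_y$. Choose a prime divisor $\Gamma'\subset Z_x$ mapping onto $\Gamma$, with ramification index $j\in\{1,2\}$. Then
\[
\operatorname{ord}_{\Gamma'}(e\otimes a)=j\operatorname{ord}_\Gamma\sigma+2(j-1),\qquad 2\operatorname{ord}_{\Gamma'}a=j\operatorname{ord}_\Gamma s+2(j-1).
\]
If $j=1$, the first equation gives $\operatorname{ord}_\Gamma\sigma\geq0$. If $j=2$, then $s$ vanishes along $\Gamma$. The second equation gives $\operatorname{ord}_{\Gamma'}a\geq2$, and again $\operatorname{ord}_\Gamma\sigma\geq0$.
\end{proof}

Let $\xi\in T_{U,y}$. By Lemma \ref{lem:vertical}, the vector $\theta_va\in H^{1,1}_x$ is the same for all lifts $v$ of $\xi$ to $x$. We denote it by $\theta_\xi a$. Also, there is a unique lift $v$ with $\nabla'_va=0$, which we call the \emph{horizontal lift}. We define
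\[
q(x,\xi)=\frac{|\theta_\xi a|^2}{|a|^2}.
\]
As $Q$ is flat and $\Phi=Q(a,\bar a)$, we have $\Lap{v}\Phi=|\nabla'_va|^2-|\theta_va|^2$. Thus $q(x,\xi)$ is the maximum of $-\Lap{v}\Phi/\Phi$ over all lifts $v$ of $\xi$. In particular, $q$ is invariant under scaling $s$. In the situation of Lemma \ref{lem:quasipsh}, it satisfies
\begin{equation}\label{eq:bound}
q(x,\xi)\leq A_0|\xi|^2.
\end{equation}

\subsection{The construction of the seminorms $M_\eps$}\label{section:construction}
The norm $N$ will agree almost everywhere with
\[
M(y,\xi)=\sup_{x\in\cE^\circ_y}q(x,\xi)^{1/2}.
\]
This supremum need not be attained. We therefore introduce a weight, as in the maximum principle of Omori--Yau.

The complement of $\cE^\circ$ is a proper closed cone in $\cE$. Hence there are an integer $d\geq1$, a line bundle $L$ on $U$, and a non-zero section $\delta$ of $\pi^*L$ which is homogeneous of degree $d$ on the fibres and vanishes on $\cE\setminus\cE^\circ$.

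Fix a chart of $U$ and $r<1$, and write $P=\Delta_r^n$. In the chart, $\delta$ is a function. The quotient $|\delta|/\Phi^d$ is invariant under scaling and bounded over $P$. After multiplying $\delta$ by a constant, we thus have over $P$
\[
u:=\log|\delta|^2-2d\log|a|^2\leq0.
\]
For $0<\eps\leq1$ and $(y,\xi)\in T_P$, define $M_\eps(y,\xi)\geq 0$ by
\begin{equation}\label{eq:Meps}
M_\eps(y,\xi)^2=\max_{x\in\cE_y\setminus\{0\}}\ q(x,\xi)\,(1-u(x))^{-\eps},
\end{equation}
where the expression on the right is defined to be $0$ if $\delta(x)=0$. By \eqref{eq:bound}, this expression is continuous in $(x,\xi)$. It is also invariant under scaling $s$. So the maximum exists, and $M_\eps$ is continuous on $T_P$. Being a maximum of seminorms, $M_\eps$ is a seminorm in $\xi$.

Where $\delta\neq 0$, the logarithm of the expression in \eqref{eq:Meps} is
\begin{equation}\label{eq:phi}
\log|\theta_\xi a|^2-\log|a|^2+\chi(u),\qquad\text{where }\chi(u)=-\eps\log(1-u).
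\end{equation}
We will use that $0<\chi'\leq\eps$ and $\chi''=(\chi')^2/\eps$ on $(-\infty,0]$.

\subsection{The Higgs field at a maximum}
The next lemma is the heart of the proof. It says that, at a maximum point, the Higgs field almost attains its operator norm on the vector $a$.

\begin{lemma}\label{lem:key}
Assume that $M_\eps(y,\xi)>0$, and let $x$ be a point at which the maximum in \eqref{eq:Meps} is attained. Let $v$ be the horizontal lift of $\xi$ to $x$, and set $\kappa=2d\,\chi'(u(x))$. Then
\[
\|\theta_v\colon H^{2,0}_x\to H^{1,1}_x\|^2\leq(1+\eps)(1+\kappa)\,q(x,\xi).
\]
\end{lemma}

\begin{proof}
Consider the holomorphic section $b=\theta_\xi a$ of $H^{1,1}$ on $\cE^\circ_y$. Let $e\in H^{2,0}_x$ be orthogonal to $a$. By Lemma \ref{lem:vertical}, we can write $e=\nabla_\sigma a$ with $\sigma$ vertical. Extend $v$ and $\sigma$ to vector fields with constant coefficients. They commute, so
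\[
\nabla_v\nabla_\sigma a=\nabla_\sigma\nabla_va=\nabla_\sigma(\nabla'_va+b)
\]
on $\cE_y^\circ$. We compare the $(1,1)$-components at $x$. Since $\nabla_\sigma a$ is a section of $H^{2,0}$ and $\nabla'_va$ vanishes at $x$, we get
\begin{equation}\label{eq:symmetry}
\theta_ve=\nabla'_\sigma b.
\end{equation}
Write this vector as $\ell b+\beta$, with $\ell\in\CC$ and $\beta$ orthogonal to $b$. Note also that $\theta_\sigma b=\theta_v\theta_\sigma a=0$.

Since $e$ is orthogonal to $a$, we have $\partial_\sigma\log|a|^2=0$ at $x$, whereas $\partial_\sigma\log|b|^2=\ell$. As $x$ is a critical point of \eqref{eq:phi} on $\cE_y^\circ$, it follows that
\[
\ell+\chi'\,\partial_\sigma u=0,\qquad\text{and hence}\qquad\chi''\,|\partial_\sigma u|^2=|\ell|^2/\eps.
\]
By \eqref{eq:griffiths}, we have at $x$
\[
\Lap{\sigma}\log|b|^2\geq\frac{|\beta|^2}{|b|^2},\qquad\Lap{\sigma}\log|a|^2=\frac{|e|^2}{|a|^2},\qquad\Lap{\sigma}\chi(u)=-\kappa\frac{|e|^2}{|a|^2}+\frac{|\ell|^2}{\eps}.
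\]
The Levi form of \eqref{eq:phi} in the direction $\sigma$ is non-positive at a maximum. Therefore
\[
\frac{|\beta|^2}{|b|^2}+\frac{|\ell|^2}{\eps}\leq(1+\kappa)\frac{|e|^2}{|a|^2}.
\]
Now let $\alpha\in\CC$. By \eqref{eq:symmetry}, we have $\theta_v(\alpha a+e)=(\alpha+\ell)b+\beta$. Using $|\alpha+\ell|^2\leq(1+\eps)(|\alpha|^2+|\ell|^2/\eps)$, we obtain
\[
\frac{|\theta_v(\alpha a+e)|^2}{|b|^2}\leq(1+\eps)\left(|\alpha|^2+\frac{|\ell|^2}{\eps}+\frac{|\beta|^2}{|b|^2}\right)\leq(1+\eps)(1+\kappa)\frac{|\alpha a+e|^2}{|a|^2}.
\]
Every vector in $H^{2,0}_x$ has the form $\alpha a+e$, so the lemma is proved.
\end{proof}

We express the resulting curvature estimate in terms of Ahlfors' supporting functions \cite{Ahlfors}. Let $\psi$ be an upper semicontinuous function from a disc to $[-\infty,\infty)$, and let $G$ be a continuous real function. We say that $\Lap{t}\psi\geq G$ holds \emph{in the sense of supports} if, for every $t_0$ with $\psi(t_0)>-\infty$, there is a smooth function $\psi_0\leq\psi$ near $t_0$ with
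\[
\psi_0(t_0)=\psi(t_0),\qquad\Lap{t}\psi_0(t_0)\geq G(t_0).
\]
Suppose this holds, and that $G>\gamma$ on a subdisc for some constant $\gamma$. Then the difference of $\psi-\gamma|t|^2$ and a harmonic function has no finite local maximum there, so $\psi-\gamma|t|^2$ is subharmonic on the subdisc. Consequently, $\Lap{t}\psi\geq G$ holds in the sense of distributions unless $\psi\equiv-\infty$.

\begin{proposition}[Curvature estimate]\label{prop:curvature}
Set $A_1=(1+2d)A_0$. Let $t\mapsto(y(t),\xi(t))$ be a holomorphic disc in $T_P$, and let $\psi(t)=\log M_\eps(y(t),\xi(t))^2$. Then, in the sense of supports,
\[
\Lap{t}\psi\geq-\eps A_1|y'|^2.
\]
If $\xi(t)=y'(t)$ for all $t$, then $\Lap{t}\psi\geq e^\psi-\eps A_1|y'|^2$ in the sense of supports.
\end{proposition}

\begin{proof}
We may assume that $t_0=0$ and $\psi(0)>-\infty$. Choose $x=(y(0),s)$, $v$ and $\kappa$ as in Lemma \ref{lem:key} for the vector $\xi(0)$. Let $w=(y'(0),\sigma)$ be the horizontal lift of $y'(0)$ to $x$. Consider the curve $x(t)=(y(t),s+t\sigma)$, and the holomorphic section $b=\theta_{\xi(t)}a$ of $H^{1,1}$ along it. The function
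\[
\psi_0=\log|b|^2-\log|a|^2+\chi(u)
\]
on this curve is smooth near $0$, and $\psi_0\leq\psi$ with equality at $0$. By \eqref{eq:griffiths}, we have at $t=0$
\[
\Lap{t}\log|a|^2=-\frac{|\theta_wa|^2}{|a|^2},\qquad\Lap{t}\chi(u)\geq\kappa\frac{|\theta_wa|^2}{|a|^2},\qquad\Lap{t}\log|b|^2\geq\frac{|\theta_w^*b|^2-|\theta_wb|^2}{|b|^2}.
\]
At $x$ we have $\theta_wb=\theta_w\theta_va=\theta_v(\theta_wa)$. Thus, by \eqref{eq:transpose} and Lemma \ref{lem:key},
\[
\frac{|\theta_wb|^2}{|b|^2}\leq(1+\eps)(1+\kappa)\frac{|\theta_wa|^2}{|a|^2}.
\]
Combining these with \eqref{eq:bound} and $\kappa\leq2d$, we find
\[
\Lap{t}\psi_0(0)\geq\frac{|\theta_w^*b|^2}{|b|^2}-\eps(1+\kappa)\,q(x,y'(0))\geq\frac{|\theta_w^*b|^2}{|b|^2}-\eps A_1|y'(0)|^2.
\]
This proves the first claim. If $\xi(0)=y'(0)$, then $w=v$, so that $(\theta_w^*b,a)=(b,\theta_va)=|b|^2$. By the Cauchy--Schwarz inequality, $|\theta_w^*b|^2/|b|^2\geq|b|^2/|a|^2\geq e^{\psi(0)}$. This proves the second claim.
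\end{proof}

\subsection{Passing to the limit}
We can now define $N$.

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Keep the notation of Section \ref{section:construction}. As $\eps$ decreases to $0$, the functions $M_\eps$ increase to a function $M_0\leq\sqrt{A_0}\,|\xi|$ which is a seminorm in $\xi$. Let $N_P$ be its upper semicontinuous regularization. Since $M_0$ is uniformly Lipschitz in $\xi$, the function $N_P(\cdot,\xi)$ is the regularization of $M_0(\cdot,\xi)$ for each fixed $\xi$. In particular, $N_P$ is a seminorm in $\xi$.

By Proposition \ref{prop:curvature}, the function $\log M_\eps^2+\eps_0A_1|y|^2$ is plurisubharmonic on $T_P$ for $\eps\leq\eps_0$. The regularization of an increasing, locally bounded above limit of plurisubharmonic functions is plurisubharmonic, and it equals the limit almost everywhere. Letting first $\eps$ and then $\eps_0$ tend to $0$, we see that $\log N_P$ is plurisubharmonic and that $N_P=M_0$ almost everywhere. In the same way, $N_P(\cdot,\xi)=M_0(\cdot,\xi)$ almost everywhere for each fixed $\xi$.

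If $\delta$ does not vanish identically on $\cE_y$, then $M_0(y,\xi)=M(y,\xi)$. So $N_P$ agrees almost everywhere with the pull-back of $M$, which is independent of the chart and of $r$. Plurisubharmonic functions which agree almost everywhere are equal. Hence the $N_P$ are the pull-backs of a single function $N$ on $T_U$, and $N$ satisfies (1).

To prove (2), restrict $\psi_\eps=\log M_\eps(\partial/\partial y_j)^2$ to a disc in $P$ on which only $t=y_j$ varies. By Proposition \ref{prop:curvature},
\begin{equation}\label{eq:ahlfors}
\Lap{t}\psi_\eps\geq e^{\psi_\eps}-\eps A_1
\end{equation}
in the sense of supports. The function $\mu=2r^2/(r^2-|t|^2)^2$ satisfies $\Lap{t}\log\mu=\mu\geq1$ and tends to infinity on the boundary of $\Delta_r$. Unless $\psi_\eps\equiv-\infty$, the function $\psi_\eps-\log\mu$ therefore has a maximum. At a maximum point, \eqref{eq:ahlfors} gives $e^{\psi_\eps}\leq\mu+\eps A_1\leq(1+\eps A_1)\mu$. Thus $e^{\psi_\eps}\leq(1+\eps A_1)\mu$ everywhere. Now let $\eps\to0$, regularize, and let $r\to1$.

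To prove (3), suppose that $N(\partial/\partial y_1)$ is a constant $c>0$. By Fubini's theorem, there is a disc as above, with $j=1$, on which $\psi_\eps$ increases to $\log c^2$ almost everywhere. By monotone convergence we may pass to the limit in \eqref{eq:ahlfors}, read as an inequality of distributions. This gives $0\geq c^2$, a contradiction.

To prove (4), suppose that $N=0$. Then $M_0=0$ in every chart, so $\theta a=0$ on $\cE^\circ$ by continuity. By \eqref{eq:griffiths}, the function $\log\Phi=\log|a|^2$ is plurisubharmonic on $\cE^\circ$. As it is continuous outside the zero section, it is plurisubharmonic there. We conclude by Proposition \ref{prop:flat}.
\end{proof}

\section{Proof of the isotriviality theorem}\label{section:proof}

Let $Y$ be a smooth projective variety, let $D$ be a normal crossings divisor on $Y$, and let $U=Y\setminus D$. Let $N$ be the function attached by Theorem \ref{thm:norm} to a family of surfaces with $P_2>0$ over $U$.

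Consider a coordinate polydisc $\Delta^n\subset Y$ in which $D=\{y_1\cdots y_k=0\}$. The universal cover of $\Delta^n\setminus D$ is a chart of $U$. Hence Theorem \ref{thm:norm}(2) gives
\begin{equation}\label{eq:poincare}
N\Big(y_j\frac{\partial}{\partial y_j}\Big)\leq\frac{1}{|\log|y_j||}\quad(j\leq k),\qquad N\Big(\frac{\partial}{\partial y_j}\Big)\leq\frac{\sqrt2}{1-|y_j|^2}\quad(j>k).
\end{equation}
By the triangle inequality, $N$ is locally bounded on $T_Y(-\log D)$. Along a positive component, much more is true.

\begin{proposition}[No poles along positive components]\label{prop:boundary}
Let $C$ be a positive component of $D$. Then $N$ is locally bounded on $T_Y$ near every point of $C$ at which $D$ is smooth.
\end{proposition}

\begin{proof}
The immersion $\widetilde C\to Y$ extends to a local diffeomorphism $W\to Y$, where $W$ is a neighbourhood of the zero section in the normal bundle. We pull back the complex structure, the divisor $D$ and the function $N$ to $W$. Then $\widetilde C$ is a smooth compact component of $D$. Extend the given metric on the normal bundle to a smooth metric on $\cO_W(\widetilde C)$, and let $\rho$ be the norm of the canonical section of this bundle.

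Choose finitely many coordinate polydiscs $\Omega_\alpha\cong\Delta^n$ in $W$, with coordinates $(t,z)$, in which $\widetilde C=\{t=0\}$ and $D$ is a union of coordinate hyperplanes. Let $\Omega'_\alpha\subset\Omega''_\alpha$ be the concentric polydiscs of radius $1/2$ and $3/4$. We may assume that the $\Omega'_\alpha$ cover $\widetilde C$. On $\Omega_\alpha$, consider the vector field $\xi_\alpha=t\,\partial/\partial t$.

These fields agree along $\widetilde C$ as sections of $T_W(-\log D)$. Indeed, if $t'$ is a local equation of $\widetilde C$, then $\xi_\alpha(t')/t'=1+O(t)$. If $z'$ is a local equation of another branch of $D$, then $\xi_\alpha(z')/z'=O(t)$. If $z'$ is any holomorphic function, then $\xi_\alpha(z')=O(t)$. Since $N$ is locally bounded on $T_W(-\log D)$, there is a constant $A_2$ with
\begin{equation}\label{eq:overlap}
N(\xi_\alpha)\leq N(\xi_\beta)+A_2\,\rho\qquad\text{on }(\Omega''_\alpha\cap\Omega''_\beta)\setminus D.
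\end{equation}
For small $R>0$, define
\[
m(R)=\sup\{N(\xi_\alpha(p))\ :\ \alpha\text{ arbitrary},\ p\in\Omega'_\alpha\setminus D,\ \rho(p)\leq R\}.
\]
By \eqref{eq:poincare}, we have $m(R)\to0$ as $R\to0$. We will show that $m(R)=O(R)$.

On $\Omega_\alpha$, write $\rho=|t|\,e^{-h(t,z)}$ with $h$ smooth. Since $C$ is positive, the Levi form of $h(0,\cdot)$ has a positive eigenvalue at every point. By compactness and Taylor's formula, there are constants $c>0$ and $0<\eta<1/4$ with the following property. For every $\alpha$ and every $z_0\in\Delta_{1/2}^{n-1}$, there are a unit vector $e$ and a quadratic polynomial $T$, with $T(0)=0$ and uniformly bounded coefficients, such that
\[
h(0,z_0+\zeta e)\geq h(0,z_0)+\operatorname{Re}T(\zeta)+2c|\zeta|^2\qquad\text{for }|\zeta|\leq\eta.
\]
Let $p=(t_0,z_0)\in\Omega'_\alpha\setminus D$ with $\rho(p)\leq R$, and consider the disc
\[
\gamma(\zeta)=\big(t_0\,e^{T(\zeta)},\ z_0+\zeta e\big),\qquad|\zeta|\leq\eta.
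\]
If $R$ is small enough, independently of $p$, then this disc lies in $\Omega''_\alpha$ and in $\bigcup_\beta\Omega'_\beta$. Moreover,
\[
\log\rho(\gamma(\zeta))\leq\log\rho(p)-2c|\zeta|^2+O(|t_0|).
\]
Thus, for $R$ small, we have $\rho\circ\gamma\leq\lambda R$ on the circle $|\zeta|=\eta$, where $\lambda=e^{-c\eta^2}<1$.

Since $\gamma(0)=p\notin D$, the disc meets $D$ in finitely many points. Away from these points, $N(\xi_\alpha)\circ\gamma$ is subharmonic by Theorem \ref{thm:norm}(1) and bounded by \eqref{eq:poincare}. It therefore extends to a subharmonic function. Its value at $0$ is at most its mean over $|\zeta|=\eta$. By \eqref{eq:overlap}, this gives $N(\xi_\alpha(p))\leq m(\lambda R)+A_2R$. Hence
\[
m(R)\leq m(\lambda R)+A_2R
\]
for all small $R$. Iterating, and using that $m(\lambda^iR)\to0$, we obtain $m(R)\leq A_2R/(1-\lambda)$.

This means that $N(\partial/\partial t)$ is bounded near $\widetilde C$ on each $\Omega'_\alpha\setminus D$. Near a smooth point of $D$, the fields $\partial/\partial z_j$ are logarithmic, so $N$ is bounded on them as well. The proposition follows from the triangle inequality.
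\end{proof}

In the next lemma, $D$ need not have normal crossings.

\begin{lemma}\label{lem:vanishing}
Let $D$ be a reduced divisor on a smooth projective variety $Y$, and let $f$ be a family of surfaces with $P_2>0$ over $U=Y\setminus D$. Assume that $N$ is locally bounded on $T_Y$ near every smooth point of $D$. If $T_Y$ is globally generated, or if $\Omega^1_Y$ is not pseudo-effective, then $f$ is birationally isotrivial.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:norm}(4), it suffices to show that $N=0$. Being locally bounded above, $\log N$ extends to a plurisubharmonic function on $T_Y$ over the smooth locus of $D$. The remaining set has codimension at least two, so $\log N$ extends to all of $T_Y$. By uniqueness of the extension, we still have $N(\lambda\xi)=|\lambda|N(\xi)$ for $\lambda\in\CC^*$.

If $N$ is not identically zero, then it is a singular metric of semi-negative curvature on the tautological bundle $\cO(-1)$ over the bundle of lines in $T_Y$. So $\Omega^1_Y$ is pseudo-effective. This settles the second case.

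Assume that $T_Y$ is globally generated. A non-zero tangent vector at a point $y\in U$ extends to a global vector field $\xi$. The function $N(\xi)$ is plurisubharmonic on $Y$, and hence constant. In a suitable chart centred at $y$, the field $\xi$ is a constant multiple of $\partial/\partial y_1$. By Theorem \ref{thm:norm}(3), the constant $N(\xi)$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Combine Proposition \ref{prop:boundary} and Lemma \ref{lem:vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C$ be a component of $D$. The normal bundle of the finite immersion $\widetilde C\to\PP^n$ is a quotient of the pull-back of $T_{\PP^n}$, so it is ample. As $\dim C\geq1$, the component $C$ is positive, and Theorem \ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:products}]
The class of the effective divisor $D_i$ is represented by a semi-positive form of constant rank. Namely, it is the sum of a translation-invariant semi-positive form on the abelian part and non-negative multiples of the Fubini--Study forms. Since $c_1(D_i)^2\neq0$, the rank is at least two. The restriction of this form to $D_i$ thus has a positive eigenvalue at every point, so $D_i$ is positive. As $T_Y$ is globally generated, Theorem \ref{thm:general} applies.
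\end{proof}

\section{Discriminant curves of families of surfaces}\label{section:plane}

Let $D\subset\PP^2$ be a reduced curve. Let $Y\to\PP^2$ be a sequence of blow-ups over the singular points of $D$ such that the reduced total transform $D'$ of $D$ has normal crossings. For an irreducible component $C$ of $D$, with strict transform $C'$, the normal bundle of $\widetilde C\to Y$ has degree
\[
\nu(C)=(C')^2-2\cdot\#\{\text{nodes of }C'\}.
\]

\begin{theorem}\label{thm:plane}
If $\nu(C)>0$ for every irreducible component $C$ of $D$, then every family of surfaces with $P_2>0$ over $\PP^2\setminus D$ is birationally isotrivial.
\end{theorem}

\begin{proof}
Each $C'$ is a positive component of $D'$. Proposition \ref{prop:boundary} imposes no condition on the other components of $D'$, so it applies to $C'$. The morphism $Y\to\PP^2$ is an isomorphism near every smooth point of $D$. Hence $N$ is locally bounded on $T_{\PP^2}$ near every such point, and we conclude by Lemma \ref{lem:vanishing}.
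\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cusps}]
We obtain normal crossings by blowing up three times over each cusp, at points where the curve has multiplicities $2$, $1$ and $1$. Therefore
\[
\nu(C)=(\deg C)^2-6\cdot\#\{\text{cusps of }C\}-2\cdot\#\{\text{nodes of }C\}.
\]
By Theorem \ref{thm:plane}, this number is non-positive for some $C$.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
Let $f_2$ and $f_3$ be general forms of degree $2$ and $3$ in $x_0,x_1,x_2$. Zariski's sextic $D=\{4f_2^3+27f_3^2=0\}$ is irreducible, and its only singularities are six ordinary cusps. On the open subset $x_i\neq0$ of $\PP^2\setminus D$, consider the family of elliptic curves
\[
E_i\colon\quad y^2=x^3+\frac{f_2}{x_i^2}\,x+\frac{f_3}{x_i^3}.
\]
On overlaps, $E_i$ and $E_j$ differ by the quadratic twist by $x_i/x_j$. So the quotients $(E_i\times E_i)/\pm1$ are canonically identified there, and their minimal resolutions glue to a family of Kummer surfaces over $\PP^2\setminus D$. These surfaces have $P_2=1$. The family is not birationally isotrivial, because the $j$-invariant of $E_i$ is not constant. Since $6^2=6\cdot6$, equality holds in Theorem \ref{thm:cusps}.
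\end{remark}

\end{document}
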